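\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title[Real and $p$-adic log canonical thresholds]
{The ascending chain condition for real and $p$-adic log canonical thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{real log canonical thresholds, local fields,
ascending chain condition, inversion of adjunction}

\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Jac}{Jac}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that real and $p$-adic log canonical thresholds in $n$
variables satisfy the ascending chain condition if and only if
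$n\leq 3$. We also determine their accumulation points for $n=3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

All fields in this paper have characteristic zero, and $K$ denotes
$\mathbb R$ or a finite extension of $\mathbb Q_p$, with its normalized
absolute value. For a nonzero $K$-analytic germ
$f\colon (K^n,0)\to (K,0)$, we put
$$
c_K(f)=\sup\{c>0 \mid |f|^{-c}\ \text{is integrable near}\ 0\in K^n\}.
$$
This is the real, or $p$-adic, log canonical threshold of $f$. Let
$\mathcal T_n(K)$ be the set of these numbers, and let
$\mathcal T_n(\mathbb C)$ be the set of the usual log canonical
thresholds of hypersurface germs in $\mathbb C^n$. The latter set
satisfies the ascending chain condition (ACC, for short) for every $n$.
We determine when the same is true over $K$.

\begin{thm}\label{thm-main}
The following statements hold.
\begin{itemize}
\item[(A)] If $n\leq 3$, then $\mathcal T_n(K)$ satisfies the ACC.
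So does the union of the sets $\mathcal T_n(K)$ over all $K$.
\item[(B)] If $n\geq 4$, then $\mathcal T_n(K)$ contains every rational
number in $(0,\frac34]$. In particular, it does not satisfy the ACC
for any $K$.
\end{itemize}
\end{thm}

The number $c_K(f)$ has an algebraic description, which makes sense for
a formal power series $f$ over any field $k$. We denote the resulting
invariant by $\lct_k(f)$ (see Definition \ref{def-threshold}). Unlike
the usual threshold, it depends on $k$. We deduce Theorem
\ref{thm-main} (A) from the following more precise result. For limits
and the expression ``almost all'', see Definition \ref{def-limit}.

\begin{thm}[Semicontinuity in three variables]\label{thm-limit}
Let $k_1,k_2,\ldots$ be fields and let $f_i\in k_i[[x_1,x_2,x_3]]$ be
nonzero nonunits. Let $k$ be a nonprincipal ultraproduct of the $k_i$
and let $f\in k[[x_1,x_2,x_3]]$ be the limit of the $f_i$. Assume that
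$f\neq 0$. Then
\begin{itemize}
\item[(i)] $\lct_{k_i}(f_i)\geq \lct_k(f)$ holds for almost all $i$, and
\item[(ii)] $\lct_{k_i}(f_i)$ converges to $\lct_k(f)$ along the
ultrafilter.
\end{itemize}
\end{thm}

In particular, a perturbation of sufficiently high order cannot lower a
threshold in three variables.

\begin{cor}\label{cor-adic}
Let $f\colon (K^3,0)\to (K,0)$ be a nonzero analytic germ. Then there
is an integer $d$ such that $c_K(g)\geq c_K(f)$ holds for every
analytic germ $g$ with the same $d$-jet as $f$.
\end{cor}

Theorem \ref{thm-limit} and its proof also give the accumulation points.

\begin{thm}\label{thm-acc}
The set of accumulation points of $\mathcal T_3(K)$ is
$\mathcal T_2(\mathbb C)\cup\{0\}$.
\end{thm}

Theorem \ref{thm-main} (B) comes from an explicit family of polynomials
(see Theorem \ref{thm-example}). For example,
\begin{equation}\label{eq-intro}
c_{\mathbb R}\left((x_1^2+x_2^2+x_3^2-x_4^{2l})^2+x_4^{4l+8}\right)
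=\frac34-\frac{1}{4l+8}
\end{equation}
holds for every $l\geq 1$. Thus the ACC already fails for sums of two
squares with an isolated real zero.

Let us compare these results with earlier work.

\begin{rem}[Complex thresholds]\label{rem-complex}
The ACC for log canonical thresholds was conjectured by Shokurov. It
was proved for smooth varieties by de Fernex, Ein, and Musta\c{t}\u{a}
\cite{dfem}, and in general by Hacon, McKernan, and Xu \cite{hmx}.
Limits of power series over ultraproducts were introduced into this
subject by de Fernex and Musta\c{t}\u{a} \cite{dfm}. The strategy of
proving the ACC by comparing a sequence with its limit, by means of
inversion of adjunction or connectedness, is due to Koll\'ar
\cite{kollar-powers} and \cite{dfem}. We follow this strategy. The
comparison theorems of those papers, however, are false over $K$ in
four variables, as \eqref{eq-intro} shows.
\end{rem}

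\begin{rem}[Real thresholds]\label{rem-real}
Collins \cite{collins} proved the ACC for $\mathcal T_2(\mathbb R)$ and
determined its accumulation points. To our knowledge, the case
$n\geq 3$ was open for every $K$. In two real variables, thresholds are
also lower semicontinuous in analytic families (see \cite{karpushkin}
and \cite{pss}). Varchenko \cite{varchenko} showed that this fails in
three variables. By Theorem \ref{thm-main}, the ACC therefore holds in
exactly one more dimension than semicontinuity in families. Our
examples are modeled on Varchenko's, in which a perturbation creates
real zeros of a definite form.
\end{rem}

The proof of Theorem \ref{thm-limit} uses resolution of singularities
and Kawakita's inversion of adjunction \cite{kawakita}. The difficulty
lies along the formal curves on which the limit $f$ is singular. These
curves need not exist for the $f_i$, so we cannot blow them up. Instead,
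we construct a ramified chart around each of them in which inversion of
adjunction applies (see Theorem \ref{thm-chart}). It is essential that
this chart is defined over $k$. This is possible because the transversal
slice has dimension two.

The paper is arranged as follows. Section \ref{sec2} contains the
definitions and the known results that we use. In Section \ref{sec3},
we construct the charts. In Section \ref{sec4}, we prove Theorem
\ref{thm-limit}, and then Theorem \ref{thm-main} (A), Corollary
\ref{cor-adic}, and Theorem \ref{thm-acc}. In Section \ref{sec5}, we
prove Theorem \ref{thm-main} (B).

\section{Preliminaries}\label{sec2}

We use the terminology of \cite{kollar-pairs} for singularities of
pairs. For a field $k$, we put $X=\mathbb A^n_k$,
$\widehat X=\Spec k[[x_1,\ldots,x_n]]$, and
$\mathfrak m=(x_1,\ldots,x_n)$. The symbol $\lct$ without a subscript
denotes the usual log canonical threshold at the origin, which is
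invariant under field extensions.

\begin{defn}[Divisors over the origin]\label{def-divisor}
A \emph{divisor over the origin} is a prime divisor $E$ on a smooth
variety with a proper birational morphism to $X$ such that $E$ is mapped
to $0$. We write $A(E)$ for its log discrepancy. We extend $A$
homogeneously to the positive multiples of $\ord_E$.
\end{defn}

The valuation $\ord_E$ extends to $k[[x_1,\ldots,x_n]]$ by continuity.
In this way, divisors over the origin correspond to divisors over the
closed point of $\widehat X$, with the same residue fields and log
discrepancies. In particular, these notions do not depend on the choice
of formal coordinates. For the formal setting, see \cite{dfm} and
\cite{jm}. If $\varphi\colon Y\to X$ is a dominant generically finite
morphism from a smooth variety and $w$ is a divisorial valuation with a
center on $Y$, then we have the ramification formula
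\begin{equation}\label{eq-ram}
A_X(w|_{k(X)})=A_Y(w)+w(\Jac\varphi).
\end{equation}

\begin{defn}[$k$-divisors and thresholds over $k$]\label{def-threshold}
A divisor $E$ over the origin is a \emph{$k$-divisor} if its function
field has a valuation which is trivial on $k$ and has residue field $k$.
For a nonzero nonunit $f\in k[[x_1,\ldots,x_n]]$, we put
$$
\lct_k(f)=\inf_E\frac{A(E)}{\ord_E f},
$$
where $E$ runs over the $k$-divisors.
\end{defn}

A divisor with a smooth $k$-point is a $k$-divisor. The condition on the
function field passes to subfields containing $k$. We clearly have
\begin{equation}\label{eq-trivial}
\lct(f)\leq\lct_k(f)\leq \frac{n}{\ord_0 f}.
\end{equation}
For a $k$-divisor $E$, we fix a valuation as in Definition
\ref{def-threshold} and compose it with $\ord_E$. The center of the
composite on a proper birational model is a $k$-point contained in the
center of $E$. We call it the \emph{marked point} of $E$ on that model.

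We use resolution of singularities in the following form (see
\cite{hironaka} and \cite{temkin}). Let $D$ be an effective divisor on a
regular excellent noetherian $\mathbb Q$-scheme. Then there is a blow-up
with regular source on which the total transform of $D$ has simple
normal crossing support, and whose center lies in the nonregular locus
of $D_{\mathrm{red}}$.

The following lemma is standard (see \cite{igusa} and \cite{saito}).

\begin{lem}\label{lem-formula}
Let $f\in k[[x_1,\ldots,x_n]]$ be a nonzero nonunit. Let
$W\to\widehat X$ be a birational morphism of finite type from a regular
scheme such that
$$
\ddiv_W f=\sum e_jD_j \quad\text{and}\quad
K_{W/\widehat X}=\sum (a_j-1)D_j,
$$
where $\sum D_j$ is a simple normal crossing divisor. Let $J$ be the set
of indices $j$ such that $D_j$ contains a $k$-point of the closed fiber.
\begin{itemize}
\item[(i)] We have $a_j\geq \lct_k(f)\,e_j$ for every $j\in J$.
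\item[(ii)] If $W\to\widehat X$ is proper, then
$\lct_k(f)=\min_{j\in J}a_j/e_j$.
\item[(iii)] If $k=K$ and $f$ is convergent, then $\lct_K(f)=c_K(f)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $y\in D_j$ be a $k$-point of the closed fiber. We take a regular
system of parameters at $y$ adapted to $\sum D_l$. A monomial valuation
with coprime positive integral weights in these parameters defines a
$k$-divisor, since its residue field is purely transcendental over $k$.
We obtain (i) by letting the weight of $D_j$ tend to infinity.

Let $E$ be a $k$-divisor. If $W\to\widehat X$ is proper, then every $D_j$
with $\ord_E D_j>0$ contains the marked point of $E$, so $j\in J$. We
have $A(E)\geq\sum a_j\ord_E D_j$ and $\ord_Ef=\sum e_j\ord_ED_j$.
Together with (i), this gives (ii).

For (iii), we take a log resolution over the ring of convergent power
series. Its $K$-points form a $K$-analytic manifold which is proper over
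a neighborhood of $0\in K^n$. By the change of variables formula,
$|f|^{-c}$ is integrable near $0$ if and only if $a_j>ce_j$ for every
$j\in J$. Hence (iii) follows from (ii).
\end{proof}

We need inversion of adjunction only on smooth varieties.

\begin{thm}[Inversion of adjunction, see \cite{kawakita}]\label{thm-inv}
Let $Y$ be a smooth variety over $k$, let $S\subset Y$ be a smooth
divisor, and let $B$ be an effective $\mathbb Q$-divisor with no
component in common with $S$. If $(S,B|_S)$ is log canonical at a point
$y\in S$, then $(Y,S+B)$ is log canonical near $y$.
\end{thm}

We also recall a well-known criterion for plane curves.

\begin{lem}\label{lem-plane}
We give $u_1$ and $u_2$ the weights $q\in\mathbb Q_{>0}$ and $1$. Let
$0\neq g\in k[[u_1,u_2]]$, and let $g_\delta$ be its part of lowest weight
$\delta$. Assume that $c\delta\leq q+1$ and that every irreducible
factor of $g_\delta$ has multiplicity at most $1/c$. Then
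$\lct(g)\geq c$.
\end{lem}

\begin{proof}
We may assume that $k$ is algebraically closed. By semicontinuity, we
have $\lct(g)\geq\lct(g_\delta)$ (see \cite[Section 8]{kollar-pairs}, and
\cite{dfm} for power series). Consider the crepant pullback of
$(\mathbb A^2,c\ddiv g_\delta)$ to the weighted blow-up. By assumption,
all its coefficients are at most one. The components of
$\ddiv g_\delta$ are closures of $\mathbb G_m$-orbits. Hence, in the
orbifold charts, their strict transforms are smooth, disjoint, and
transversal to the exceptional curve. Therefore the pair is log
canonical.
\end{proof}

\begin{defn}[Limits, see \cite{dfm}]\label{def-limit}
We fix a nonprincipal ultrafilter on the positive integers. A statement
holds for \emph{almost all} $i$ if the set of $i$ for which it holds
belongs to the ultrafilter. Let $k$ be the ultraproduct of fields $k_i$.
The \emph{limit} of a sequence $f_i\in k_i[[x_1,\ldots,x_n]]$ is the
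series over $k$ each of whose coefficients is represented by the
sequence of the corresponding coefficients of the $f_i$.
\end{defn}

\begin{rem}\label{rem-spread}
Finitely many varieties, morphisms, and divisors over $k$ are defined
over a finitely generated $\mathbb Q$-algebra $R\subset k$.
Representatives of its generators define homomorphisms $R\to k_i$ for
almost all $i$. Any given nonzero element of $R$ has nonzero image for
almost all $i$. By base change, we get objects over $k_i$, which we
indicate by a subscript $i$. Every property which spreads out over a
dense open subset of $\Spec R$ holds for almost all $i$. This applies to
smoothness, properness, equalities of divisors, and log canonicity.
Conversely, if $Y$ is a $k$-variety, then points $y_i\in Y_i(k_i)$
define a point $y\in Y(k)$.
\end{rem}

One half of Theorem \ref{thm-limit} holds in every dimension.

\begin{lem}\label{lem-upper}
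Let $f\neq 0$ be the limit of nonzero nonunits $f_i$, and let $E$ be a
$k$-divisor. Then $\lct_{k_i}(f_i)\leq A(E)/\ord_Ef$ holds for almost
all $i$.
\end{lem}

\begin{proof}
We realize $E$ as a smooth divisor on a smooth proper birational model.
It contains its marked point, so it is geometrically irreducible. Let
$P$ be the Taylor polynomial of $f$ of degree $d=\ord_Ef$. For almost
all $i$, the divisor $E_i$ is a $k_i$-divisor with $A(E_i)=A(E)$ and
$\ord_{E_i}P_i=d$, and we have $f_i-P_i\in\mathfrak m^{d+1}$. Hence
$\ord_{E_i}f_i=d$.
\end{proof}

\section{On charts along formal curves}\label{sec3}

In this section, we study a power series in $k[[t,u_1,u_2]]$ near the
curve $u_1=u_2=0$.

\begin{defn}[Admissible substitutions]\label{def-adm}
An \emph{admissible substitution} over $k$ is a substitution $\Phi$ of
the form
$$
t=\tau^N,\qquad u_1=\tau^{p_1}U_1+\eta(\tau,U_2),\qquad
u_2=\tau^{p_2}U_2,
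$$
where $N$, $p_1$, and $p_2$ are positive integers and
$\eta\in\tau U_2\,k[\tau,U_2]$. For $0\neq g\in k[[t,u_1,u_2]]$, we have
$g\circ\Phi\in k[U_1,U_2][[\tau]]$. We write
$$
g\circ\Phi\equiv\tau^eG(U_1,U_2)\pmod{\tau^{e+1}}
$$
with $G\neq 0$. We call $e$ the \emph{order} and $G$ the \emph{leading
polynomial} of $g$ with respect to $\Phi$.
\end{defn}

Both $e$ and $G$ depend only on the $e$-jet of $g$ and on $\Phi$ modulo
$\tau^{e+1}$. The Jacobian of $\Phi$ is $N\tau^{N+p_1+p_2-1}$.

\begin{thm}\label{thm-chart}
Let $0\neq g\in k[[t,u_1,u_2]]$, let $a$ be a positive integer, and let
$c\in\mathbb Q_{>0}$. Assume that
$$
A(E)+(a-1)\ord_Et\geq c\ord_Eg
$$
holds for every $k$-divisor $E$. Then, after a $k$-linear change of
$u_1$ and $u_2$, there is an admissible substitution over $k$ such that
\begin{itemize}
\item[(i)] $ce\leq aN+p_1+p_2$, and
\item[(ii)] $(\mathbb A^2_k,c\ddiv G)$ is log canonical at the origin.
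\end{itemize}
Moreover,
\begin{itemize}
\item[(iii)] the usual threshold of $g$ as an element of
$k((t))[[u_1,u_2]]$ is at least $c$.
\end{itemize}
\end{thm}

The proof is a version of Varchenko's construction of adapted
coordinates \cite{varchenko} for a valuation of rank two. As in
\cite{pss}, we argue with clusters of Puiseux roots.

\begin{proof}
We put $F=k((t))$ and regard $g$ as an element of $F[[u_1,u_2]]$. Let $d$
be its order. Since $k$ is infinite, we may assume, after a $k$-linear
change, that $u_1^d$ occurs in $g$.

\setcounter{step}{0}
\begin{step}\label{step-c1}
We check that (i) holds for every admissible substitution.

The restriction of $\ord_\tau$ to $k(t,u_1,u_2)$ is $m\ord_E$ for some
$m>0$ and some divisor $E$ over the origin. The function field of $E$ is
contained in $k(U_1,U_2)$, so $E$ is a $k$-divisor. By \eqref{eq-ram}, we
have $mA(E)=N+p_1+p_2$. We also have $m\ord_Et=N$ and $m\ord_Eg=e$. Hence
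(i) follows from the assumption.
\end{step}

\begin{step}\label{step-c2}
We attach an admissible substitution to any $\zeta\in u_2F[u_2]$,
$q\in\mathbb Q_{>0}$, and $s\in\mathbb Q$.

We write
$$
g(u_1+\zeta,u_2)=\sum g_{\alpha\beta}u_1^\alpha u_2^\beta,
\qquad g_{\alpha\beta}\in F.
$$
There is a constant $C\geq 0$ such that all coefficients of $\zeta$ have
$t$-order at least $-C$. Then $\ord_tg_{\alpha\beta}\geq -C\beta$. Let
$(\delta,\varepsilon)$ be the lexicographic minimum of
$$
(q\alpha+\beta,\ s\alpha+\ord_tg_{\alpha\beta})
$$
over the nonzero terms. Let $G$ be the sum of
$\lambda_{\alpha\beta}U_1^\alpha U_2^\beta$ over the terms attaining this
minimum, where $\lambda_{\alpha\beta}\in k$ is the leading coefficient of
$g_{\alpha\beta}$.

We choose $N$ with $Nq,Ns\in\mathbb Z$. For a large integer $M$, we put
$$
p_1=N(qM+s),\qquad p_2=NM,\qquad
\eta=\zeta|_{t=\tau^N,\ u_2=\tau^{p_2}U_2}.
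$$
Then $\eta\in\tau U_2\,k[[\tau]][U_2]$. After the substitution, the term
with index $(\alpha,\beta)$ has $\tau$-order
$$
N\bigl(M(q\alpha+\beta)+s\alpha+\ord_tg_{\alpha\beta}\bigr)
\geq N\left(M-C-\frac{|s|}{q}\right)(q\alpha+\beta).
$$
If $q\alpha+\beta>\delta$, then $q\alpha+\beta\geq\delta+1/N$. Therefore,
for $M\gg0$, the order of $g$ is $e=N(M\delta+\varepsilon)$ and its
leading polynomial is $G$. By truncating $\eta$ modulo $\tau^{e+1}$, we
get an admissible substitution with the same $e$ and $G$.

Step \ref{step-c1} gives $c(M\delta+\varepsilon)\leq a+s+(q+1)M$. By
letting $M\to\infty$, we obtain
\begin{equation}\label{eq-degree}
c\delta\leq q+1.
\end{equation}
\end{step}

\begin{step}\label{step-c3}
We choose $\zeta$, $q$, and $s$.

By \eqref{eq-degree} for $\zeta=0$ and $q=1$, we have $cd\leq2$. If
$cd\leq1$, then we take $\zeta=0$, $q=1$, and $s=0$. For the rest of this
step, we assume that $1<cd\leq2$.

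By the Weierstrass preparation theorem, $g$ is the product of a unit of
$F[[u_1,u_2]]$ and $\prod_{j=1}^d(u_1-\rho_j)$. The $\rho_j$ lie in an
algebraic closure $\Omega$ of $F((u_2))$. They are Puiseux series in
$u_2$ of order at least one with coefficients in $\overline F$. For
$0\neq\rho\in\Omega$ with leading term $\theta u_2^b$, we put
$$
\nu(\rho)=(b,\ord_t\theta)\in\mathbb Q^2,
$$
where $\mathbb Q^2$ has the lexicographic order. This valuation is
trivial on $\mathbb Q$ and invariant under the Galois group of $\Omega$
over $F((u_2))$.

A \emph{disc} is a set $\{\rho\mid\nu(\rho-\rho_0)\geq r\}$ with
$\rho_0\in\Omega$ and $r\in\mathbb Q^2\cup\{\infty\}$. We call it
\emph{heavy} if it contains more than $1/c$ of the $\rho_j$, counted with
multiplicity. Heavy discs exist since $d>1/c$. Since $d\leq2/c$, any two
heavy discs have a common root, so one of them contains the other. Every
heavy disc contains a heavy disc with $\rho_0=\rho_j$ and
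$r=\nu(\rho_j-\rho_l)$ for some $j$ and $l$, possibly equal. Hence there
is a smallest heavy disc $\Delta$. It is Galois invariant.

Let $\sigma$ be the arithmetic mean of the roots in $\Delta$. Then
$\sigma\in\Delta$ because $\nu$ is trivial on $\mathbb Q$, and
$\sigma\in u_2F[[u_2]]$ because $\sigma$ is Galois invariant.

Suppose that $\Delta=\{\sigma\}$. Then $\sigma$ is a root of multiplicity
$\mu>1/c$. We take a large integer $q$, and we let $\zeta$ be the
truncation of $\sigma$ modulo $u_2^q$. Then $\delta\geq q\mu$, which
contradicts \eqref{eq-degree}. Hence
$$
\Delta=\{\rho\mid\nu(\rho-\sigma)\geq(q,s)\}
$$
for some $(q,s)\in\mathbb Q^2$ with $q\geq1$. We use this pair $(q,s)$,
and we let $\zeta$ be a truncation of $\sigma$ with
$\ord_{u_2}(\sigma-\zeta)>q$.
\end{step}

\begin{step}\label{step-c4}
We prove (ii) and (iii).

We claim that every irreducible factor of $G$ has multiplicity at most
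$1/c$. This is clear when $cd\leq1$, since then $\deg G=d$. Assume that
$cd>1$. The lexicographic initial form in Step \ref{step-c2} is
multiplicative, and a unit contributes a nonzero constant. The factor
$u_1-(\rho_j-\zeta)$ contributes $U_1-\theta_jU_2^q$ with
$\theta_j\in\overline k$ if $\rho_j\in\Delta$. Otherwise it contributes a
constant multiple of a rational power of $U_2$. Thus
$$
G=\lambda\,U_2^b\prod_{\rho_j\in\Delta}(U_1-\theta_jU_2^q)
$$
for some $\lambda\neq0$ and $b\geq0$. The roots with a given value of
$\theta_j$ lie in a disc strictly smaller than $\Delta$. Hence there are
at most $1/c$ of them. If $\Delta$ contains $\mu$ roots, then
$\delta=b+q\mu$ and $c\mu>1$. So \eqref{eq-degree} gives $cb<1$. This
proves the claim.

The polynomial $G$ is weighted homogeneous of weight $\delta$. Hence (ii)
follows from the claim, \eqref{eq-degree}, and Lemma \ref{lem-plane}.

Let $g_\delta\in F[u_1,u_2]$ be the part of $g(u_1+\zeta,u_2)$ of weight
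$\delta$. The polynomial $t^{-\varepsilon}g_\delta(t^sU_1,U_2)$ has
coefficients in $k[[\tau]]$ and reduces to $G$ modulo $\tau$. Its
primitive nonconstant factors are weighted homogeneous, so their
reductions are nonconstant. By Gauss's lemma and the claim, every
irreducible factor of $g_\delta$ has multiplicity at most $1/c$. Lemma
\ref{lem-plane} over $F$ now gives (iii).
\end{step}
This proves Theorem \ref{thm-chart}.
\end{proof}

\section{Proof of Theorem \ref{thm-limit}}\label{sec4}

We first prove Theorem \ref{thm-limit}. Its consequences are treated at
the end of the section.

\begin{proof}[Proof of Theorem \ref{thm-limit}]
By Lemma \ref{lem-upper}, it is enough to prove (i). We put
$c=\lct_k(f)$, which is a positive rational number by Lemma
\ref{lem-formula}. Suppose that (i) fails. Then, for almost all $i$, there
is a $k_i$-divisor $E_i$ with
\begin{equation}\label{eq-bad}
A(E_i)<c\ord_{E_i}f_i.
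\end{equation}
We replace $f_i$ by its Taylor polynomial of degree
$\max\{i,\ord_{E_i}f_i\}$. This changes neither \eqref{eq-bad} nor the
limit $f$. Thus we may assume that every $f_i$ is a polynomial.

\setcounter{step}{0}
\begin{step}\label{step-m1}
We construct charts along the singular curves of $f$.

The nonregular locus of $(\ddiv f)_{\mathrm{red}}\subset\widehat X$ is
closed and has dimension at most one. Let $\Gamma_1,\ldots,\Gamma_l$ be
its one-dimensional components. Each $\Gamma_j$ is the spectrum of a
complete local domain, so it is unibranch. We blow up the origin and then
finitely many closed points over it. In this way, we get $X'\to X$ such
that the strict transforms of the $\Gamma_j$ in $X'\times_X\widehat X$ are
regular and disjoint. We may also assume that each of them meets the
reduced fiber over the origin transversally at a smooth point $y_j$ of
that fiber.

Assume that $y_j$ is a $k$-point. Then the points blown up below $y_j$ are
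$k$-points. Hence a neighborhood of $y_j$ is an open subset of
$\Spec k[t,z_1,z_2]$, where $y_j$ is the origin and $x_1,x_2,x_3$ are
polynomials in $t,z_1,z_2$. Near $y_j$, the reduced fiber is $(t=0)$, and
the Jacobian of $X'\to X$ is the product of a unit and $t^{a-1}$ for some
$a\geq1$. The strict transform of $\Gamma_j$ is given by $z=\gamma(t)$
with $\gamma\in(tk[[t]])^{\oplus2}$.

We put $u=z-\gamma(t)$. By \eqref{eq-ram} and the definition of $c$, the
pullback of $f$ to $k[[t,u_1,u_2]]$ satisfies the assumption of Theorem
\ref{thm-chart}. After a linear change of $z$, we get $N$, $p_1$, $p_2$,
$\eta$, $e$, and $G$ as in that theorem. We fix an integer $r$ which is
larger than $e$ and $p_1+p_2$ for every such $j$. Let $\gamma^r$ be the
Taylor polynomial of $\gamma$ of degree $r$. The formulas
\begin{equation}\label{eq-chart}
t=\tau^N,\qquad
z=\gamma^r(\tau^N)+\bigl(\tau^{p_1}U_1+\eta(\tau,U_2),\ \tau^{p_2}U_2\bigr)
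\end{equation}
define a generically finite morphism
$\varphi\colon\Spec k[\tau,U_1,U_2]\to X$. It has the following
properties:
\begin{itemize}
\item[(a)] the pullbacks of $x_1,x_2,x_3$ are divisible by $\tau$, and
$f\circ\varphi\equiv\tau^eG$ modulo $\tau^{e+1}$,
\item[(b)] $(\mathbb A^2_k,c\ddiv G)$ is log canonical at the origin, and
\item[(c)] near the origin, $\Jac\varphi$ is the product of a unit and
$\tau^{b-1}$, where $b=aN+p_1+p_2\geq ce$.
\end{itemize}

For every $j$ such that $y_j$ is a $k$-point, we blow up the closed point
of the strict transform of $\Gamma_j$ a further $r$ times. Let
$X''\to X'$ be the result. For each $1\leq j\leq l$, let $y''_j\in X''$ be
the closed point of the strict transform of $\Gamma_j$. If $y''_j$ is a
$k$-point, then so is $y_j$. In this case, both components of
$(z-\gamma^r(t))/t^r$ are regular at $y''_j$, and the reduced fiber near
$y''_j$ is $(t=0)$.
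\end{step}

\begin{step}\label{step-m2}
We resolve $f$ away from the points $y''_j$.

We put $X^\circ=X''\setminus\{y''_1,\ldots,y''_l\}$. Let
$\widehat X^\circ$ be the complement of the strict transforms of the
$\Gamma_j$ in $X''\times_X\widehat X$. On $\widehat X^\circ$, the support of
$\ddiv f$ contains the closed fiber and is regular outside it. Hence
there is a log resolution $\widehat Y\to\widehat X^\circ$ of $\ddiv f$
which is the blow-up of an ideal containing a power of $\mathfrak m$.

The fibers over the origin in $X^\circ$ and $\widehat X^\circ$ have the
same infinitesimal neighborhoods. So this ideal comes from an ideal on
$X^\circ$ containing a power of $\mathfrak m$. Let $Y\to X^\circ$ be its
blow-up. Then $Y$ and $\widehat Y$ have the same completion along the
fiber over the origin. In particular, $Y$ is a smooth variety, and its
reduced fiber $S=\sum S_m$ is a simple normal crossing divisor. We write
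$$
K_{Y/X}=\sum(a_m-1)S_m\quad\text{and}\quad e_m=\ord_{S_m}f.
$$

We now apply Remark \ref{rem-spread} to $X''$, $Y$, and the morphisms
$\varphi$. The marked points of the $E_i$ on $X''_i$ define a $k$-point
$y''\in X''$ over the origin. We distinguish two cases according to its
position.
\end{step}

\begin{step}\label{step-m3}
We assume that $y''=y''_j$ for some $j$ and derive a contradiction.

In this case $y_j$ is a $k$-point, so we have the chart \eqref{eq-chart}.
For almost all $i$, every function which is regular at $y''_{j,i}$ has
nonnegative order along $E_i$. Hence $\ord_{E_i}t>0$, and both components
of $z-\gamma^r_i(t)$ have order at least $r\ord_{E_i}t$.

Let $w$ be an extension of $\ord_{E_i}$ to $k_i(\tau,U_1,U_2)$. Then
$w(\tau)>0$. Since $r>p_1+p_2$, the second component of \eqref{eq-chart}
gives $w(U_2)>p_1w(\tau)$. Since $U_2$ divides $\eta_i$, the first
component then gives $w(U_1)>0$. Thus $w$ is centered at the origin of
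$V=\Spec k_i[\tau,U_1,U_2]$.

By (a), the class of $f_i\circ\varphi_i$ modulo $\tau^{e+1}$ depends only
on the $e$-jet of $f_i$. Therefore, for almost all $i$, we have
$f_i\circ\varphi_i=\tau^eh_i$, where $h_i$ is a polynomial with
$h_i|_{\tau=0}=G_i$. By (b) and Theorem \ref{thm-inv}, the pair
$(V,\ddiv\tau+c\ddiv h_i)$ is log canonical near the origin. So
$A_V(w)\geq w(\tau)+c\,w(h_i)$. By \eqref{eq-ram} and (c), we obtain
$$
A(E_i)=A_V(w)+(b-1)w(\tau)\geq ce\,w(\tau)+c\,w(h_i)=c\ord_{E_i}f_i.
$$
This contradicts \eqref{eq-bad}.
\end{step}

\begin{step}\label{step-m4}
We assume that $y''\in X^\circ$ and derive a contradiction.

Since $Y_i\to X_i^\circ$ is proper, $E_i$ has a marked point $v_i$ on $Y_i$
for almost all $i$. These points define a $k$-point $v\in S$. We work
near $v$ and discard the components of $S$ which do not contain $v$. Let
$S_1$ be one of the remaining components, and let $s_m$ be a local
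equation of $S_m$.

In the completed local ring at $v$, we have $f=\prod s_m^{e_m}\cdot h$.
Here $h$ is the product of a unit and a monomial in parameters which
complete the $s_m$ to a regular system. We apply Lemma
\ref{lem-formula} (i) to $\widehat Y$ at $v$. It shows that
\begin{equation}\label{eq-vertical}
ce_m\leq a_m
\end{equation}
for every $m$, and that all coefficients of $c\ddiv h$ are at most one.

Let $P$ be a Taylor polynomial of $f$ of degree at least $\max e_m$. We
write $\ddiv_YP=\sum e_mS_m+D$. Since $f-P$ is divisible by
$\prod s_m^{e_m+1}$, the divisor $D$ is effective, and $D|_{S_1}$ agrees
with $\ddiv (h|_{S_1})$ in the completion at $v$. Hence
$$
\bigl(S_1,(S-S_1+cD)|_{S_1}\bigr)
$$
is log canonical at $v$. This pair is of finite type over $k$. So the
corresponding pair over $k_i$ is log canonical at $v_i$ for almost all
$i$.

For almost all $i$, the difference $f_i-P_i$ is divisible by
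$\prod s_{m,i}^{e_m+1}$. Therefore
$$
\ddiv_{Y_i}f_i=\sum e_mS_{m,i}+B_i
$$
near $v_i$, where $B_i$ is effective and
$B_i|_{S_{1,i}}=D_i|_{S_{1,i}}$. By Theorem \ref{thm-inv}, the pair
$(Y_i,\sum S_{m,i}+cB_i)$ is log canonical near $v_i$. The crepant
pullback of $c\ddiv f_i$ to $Y_i$ is
$$
\sum(1-a_m+ce_m)S_{m,i}+cB_i.
$$
By \eqref{eq-vertical}, it is at most $\sum S_{m,i}+cB_i$. Since the
center of $E_i$ contains $v_i$, we get $A(E_i)\geq c\ord_{E_i}f_i$. This
contradicts \eqref{eq-bad}.
\end{step}
Both cases are impossible, so (i) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} (A)]
We have $\mathcal T_n(K)\subset\mathcal T_{n+1}(K)$, so we may assume that
$n=3$. Suppose that $c_i=c_{K_i}(f_i)$ is strictly increasing, where the
field $K_i$ may vary with $i$. By Lemma \ref{lem-formula} (iii) and
\eqref{eq-trivial}, we have $\ord_0f_i\leq3/c_1$. Hence the limit $f$ is
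nonzero. Theorem \ref{thm-limit} shows that $c_i\geq\lim_jc_j$ for some
$i$, which is absurd.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-adic}]
Otherwise, there are nonzero germs $g_i$ with $g_i-f\in\mathfrak m^i$ and
$c_K(g_i)<c_K(f)$. Their limit is $f$, regarded as a series over the
ultrapower $k$ of $K$. Lemma \ref{lem-upper} for the constant sequence
gives $c_K(f)\leq\lct_k(f)$. Theorem \ref{thm-limit} gives
$\lct_k(f)\leq c_K(g_i)$ for almost all $i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-acc}]
Assume that $c_K(f_i)\to c>0$ and that $c_K(f_i)\neq c$ for every $i$. By
\eqref{eq-trivial}, the limit $f$ is nonzero. By Theorem \ref{thm-limit},
we have $c=\lct_k(f)$ and $c_K(f_i)>c$ for almost all $i$. By Lemma
\ref{lem-upper}, no $k$-divisor attains $\lct_k(f)$.

We use the notation of Step \ref{step-m1} in the proof of Theorem
\ref{thm-limit}. We take a log resolution $W\to X'\times_X\widehat X$ of
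$\ddiv f$ which is an isomorphism outside the closed fiber and the strict
transforms of the $\Gamma_j$. By Lemma \ref{lem-formula} (ii), the number
$c$ is attained by a component $D$ of $\ddiv_Wf$ which contains a
$k$-point of the closed fiber. This component is not contained in the
closed fiber, since it would then be a $k$-divisor.

If $D$ is not exceptional, then $1/c$ is an integer, so
$c\in\mathcal T_2(\mathbb C)$. Otherwise $D$ is mapped onto the strict
transform of some $\Gamma_j$, and $y_j$ is a $k$-point. The divisor $D$
shows that the usual threshold of $f$ at the generic point of $\Gamma_j$
is at most $c$. By Theorem \ref{thm-chart} (iii), it equals $c$. Thus $c$
is the usual threshold of a power series in two variables over $k((t))$.
By \cite{dfm}, the usual threshold of a power series in $n$ variables
over any field of characteristic zero belongs to
$\mathcal T_n(\mathbb C)$. Hence $c\in\mathcal T_2(\mathbb C)$.

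Conversely, let $c\in\mathcal T_2(\mathbb C)$ with $c<1$. By Varchenko's
theorem (see \cite{varchenko} and \cite{kollar-powers}), the threshold of
a plane curve germ is that of its Newton polygon in suitable
coordinates. So $c$ is the threshold of a monomial ideal in $x_1$ and
$x_2$. Let $g$ be a general $\mathbb Q$-linear combination of its monomial
generators. Then
$$
\lct(g)=c=\inf_w\frac{w(x_1)+w(x_2)}{w(g)},
$$
where $w$ runs over the monomial valuations with positive integral
weights. For $m\gg0$, the Thom--Sebastiani formula (see
\cite[Section 8]{kollar-pairs}) gives $\lct(g+x_3^m)=c+1/m$. Monomial
valuations define $K$-divisors, so $\lct_K(g+x_3^m)\leq c+1/m$. By
\eqref{eq-trivial}, we obtain $c+1/m\in\mathcal T_3(K)$.

It remains to treat $1$ and $0$. The field $K$ has an anisotropic ternary
quadratic form $Q$, for example, the norm form on the pure quaternions
in a quaternion division algebra. Then $|Q(x)|$ is comparable to
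$\|x\|^2$. Hence $c_K(Q(x_1,x_2,x_3^m))=1+\frac{1}{2m}$. Finally, we have
$c_K(x_1^m)=1/m$.
\end{proof}

\section{Thresholds in four variables}\label{sec5}

In four variables, a transversal slice of a curve has dimension three,
so it carries an anisotropic ternary form. We show that this destroys
the ACC. We fix an anisotropic quadratic form $Q$ on $K^3$. After scaling
it, we may assume that $Q$ represents $1$.

\begin{thm}\label{thm-example}
Let $j\geq2$, $l\geq1$, and $m>2jl$ be integers. We put
$$
f=\bigl(Q(x_1,x_2,x_3)-y^{2l}\bigr)^j+y^m.
$$
Then
$$
c_K(f)=\frac1j+\frac{l+1}{m}.
$$
\end{thm}

\begin{proof}
We put
$$
c_0=\frac1j+\frac{l+1}{m}\quad\text{and}\quad
c_1=\frac1j+\frac{l+1}{2jl}=\frac{3l+1}{2jl}.
$$
Then $c_0<c_1\leq1$. It is enough to show that, for $0<c<c_1$, the
function $|f|^{-c}$ is integrable near the origin if and only if $c<c_0$.
We fix a large constant $C$ and divide a small neighborhood of the origin
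into two regions.

Assume first that $\|x\|\geq C|y|^l$. Since $Q$ is anisotropic and
$m>2jl$, the function $|f|$ is comparable to $\|x\|^{2j}$ on this region.
By integrating in $y$, we see that the integral of $|f|^{-c}$ is bounded
by a constant multiple of
$$
\int_{\|x\|\leq1}\|x\|^{1/l-2jc}\,dx.
$$
This is finite since $c<c_1$.

On the other region, we put $x=y^l\xi$ with $\|\xi\|\leq C$. We set
$\beta=3l-2jlc$ and $\mu=m-2jl$. Then $\beta>-1$ and $\mu>0$, and we have
$$
|f|^{-c}\,dx\,dy=|y|^\beta\,\bigl|(Q(\xi)-1)^j+y^\mu\bigr|^{-c}\,d\xi\,dy.
$$
This is integrable near every point $(\xi,0)$ with $Q(\xi)\neq1$. The
quadric $Q(\xi)=1$ is smooth and has $K$-points, all of which satisfy
$\|\xi\|<C$. Near each of them, $s=Q(\xi)-1$ is part of a coordinate
system. By compactness, it remains to decide when
$$
|y|^\beta\,|s^j+y^\mu|^{-c}
$$
is integrable near $0\in K^2$.

Outside the origin, the curve $s^j+y^\mu=0$ is smooth and disjoint from
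$(y=0)$. Since $c<1$ and $\beta>-1$, the function is locally integrable
there. We fix $\pi\in K$ with $0<|\pi|<1$. The map
$(s,y)\mapsto(\pi^\mu s,\pi^jy)$ multiplies the integral over a weighted
annulus by
$$
|\pi|^{\mu+j+j\beta-j\mu c}=|\pi|^{jm(c_0-c)}.
$$
By summing over the annuli, we see that the integral is finite if and
only if $c<c_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} (B)]
We may assume that $n=4$. The intervals $(\frac1j,\frac{3}{2j}]$ with
$j\geq2$ cover $(0,\frac34]$. Hence a given rational number in
$(0,\frac34]$ can be written as $\frac1j+\rho$ with
$0<\rho\leq\frac{1}{2j}$. We choose a positive integer $m$ such that
$l=\rho m-1$ is a positive integer. Then $2jl<2j\rho m\leq m$. By Theorem
\ref{thm-example}, we have $\frac1j+\rho\in\mathcal T_4(K)$.
\end{proof}

\begin{rem}\label{rem-final}
For $j=2$ and $m=4l+8$, Theorem \ref{thm-example} gives
$c_K(f)=\frac34-\frac{1}{4l+8}$, as in \eqref{eq-intro}. These polynomials
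converge $\mathfrak m$-adically to $Q^2$ as $l\to\infty$, and
$c_K(Q^2)=\frac34$. Hence Theorem \ref{thm-limit} (i) and Corollary
\ref{cor-adic} also fail in four variables over every $K$.
\end{rem}

\end{document}
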